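# Tori need exponentially many vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simplicial complex carrying $d$ classes in $H^1(\,\cdot\,;\mathbb Q)$ with nonzero product has at least $2^{d/2+1}-1$ vertices. The same holds for every triangulation of a closed enlargeable $d$-manifold, such as a torus or a manifold of nonpositive curvature. The best previous bound was $\exp(\Omega(\sqrt d))$. For complexes the base $\sqrt2$ is optimal: we construct a complex with $2^{d/2+o(d)}$ vertices that is homotopy equivalent to $T^d$, disproving a conjecture of Lee, Lim and Nevo. We also show that the least number of facets in a triangulation of $T^d$ is $d^{d/2}e^{O(d)}$.

## 1. Introduction

What does the fundamental group force about face numbers? Let $m$ be the least number of generators of $\pi_1$. Klee [K] proved $h_2\ge\binom{d+1}{2}m$ for pure balanced $d$-dimensional complexes and posets whose faces of codimension at least 2 have connected links. Murai and Novik [MN] removed the balance hypothesis. They also proved Kalai's conjecture that $g_2\ge\binom{d+2}{2}m$ for normal pseudomanifolds of dimension $d\ge3$.

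These inequalities see only the number of generators. For the torus $T^d$, the basic test case, they give $\Omega(d^{3/2})$ vertices. We prove inequalities that see the large-scale dimension of the group.

### Previous results

**Vertices.** Kühnel and Lassmann [KL] triangulated $T^d$ with $2^{d+1}-1$ vertices, and Lutz [L, Conjecture 21] conjectured that this is optimal. Lee, Lim and Nevo [LLN] proved this for $d=3$. They conjectured the same bound for every complex with the cohomology ring of $T^d$ [LLN, Conjecture 4.1].

For general $d$, the quadratic lower bound of Arnoux and Marin [AM] stood until Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [F+] proved the bound $\exp(\Omega(\sqrt d))$. Their bound holds for all closed aspherical manifolds and for $\mathbb{RP}^d$. For $\mathbb{RP}^d$ they show that it is sharp.

**Facets.** The standard triangulations of $T^d$ have at least $d!$ facets, while the known lower bounds are exponential. Avvakumov and Karasev [AK] survey those bounds, prove a bound of about $e^d/\sqrt{2\pi d}$ for periodic triangulations of $\mathbb R^d$, and suggest that the truth is superexponential.

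### New results

Throughout, $d\ge2$. Following Gromov and Lawson [GL], but with no spin condition, call a closed connected Riemannian $d$-manifold *enlargeable* if, for every $\eta>0$, some oriented cover has an $\eta$-Lipschitz map to $S^d$ that is constant outside a compact set and has nonzero degree. Tori and all closed manifolds of nonpositive sectional curvature are enlargeable: rescale the inverse of the exponential map of the universal cover.

**Theorem A.** *Let $X$ be a finite simplicial complex. Suppose that $X$ triangulates an enlargeable $d$-manifold, or that some $d$ classes in $H^1(X;\mathbb Q)$ have nonzero product. Then some vertex of $X$ has at least $2^{d/2+1}-2$ neighbours. In particular, $X$ has at least $2^{d/2+1}-1$ vertices.*

The small triangulations of $\mathbb{RP}^d$ in [F+] show that $\mathbb Q$ cannot be replaced by $\mathbb F_2$.

The *covering type* $\operatorname{ct}(Y)$ of Karoubi and Weibel [KW] is the least number of vertices of a simplicial complex homotopy equivalent to $Y$.

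**Theorem B.** *The covering type of the torus satisfies*
$$2^{d/2+1}-1\ \le\ \operatorname{ct}(T^d)\ \le\ 2^{d/2}\,e^{O(\sqrt{d\log d})}.$$
*In particular, Conjecture 4.1 of [LLN] is false for all large $d$.*

By a *generalized complex* we mean a finite CW complex in which each cell has a characteristic map from a standard simplex, whose restriction to each face is, up to reordering vertices, the characteristic map of a cell. This includes simplicial complexes, simplicial posets, $\Delta$-complexes, and $\mathbb Z^d$-periodic triangulations of $\mathbb R^d$ modulo $\mathbb Z^d$.

**Theorem C.** *Let $M$ be an enlargeable $d$-manifold. Every generalized complex homeomorphic to $M$ has at least $(d/16)^{d/2}$ facets. Every singular cycle representing a nonzero class in $H_d(M;\mathbb Q)$ involves at least that many simplices.*

*Conversely, $T^d$ has a simplicial triangulation with at most $(Cd)^{d/2}$ facets, where $C$ is an absolute constant.*

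All the lower bounds come from one inequality. Write $S^d=\mathbb R^d\cup\{\infty\}$, with the round metric. Call a generalized complex $X$ *$d$-enlargeable* if for every $\eta>0$ there are a covering space $\widetilde X$ and a continuous map $F:\widetilde X\to S^d$ such that:

- $F=\infty$ outside a compact set;
- the image of every cell has diameter at most $\eta$;
- no homotopy that is stationary outside a compact set joins $F$ to the constant map $\infty$.

Let $f_j(u)$ be the number of $j$-cells at the vertex $u$. A cell is counted once for each vertex of its model simplex that maps to $u$.

**Theorem D.** *If $X$ is $d$-enlargeable and $k\ge2$ is an integer, then some vertex $u$ satisfies*
$$\sum_{j\ge0}\frac{f_j(u)}{j+1}\binom{k-1}{j}\ \ge\ k^{d/2}.\tag{1}$$
*Consequently $\sum_j f_j(X)\binom{k-1}{j}\ge k^{d/2}$.*

For a simplicial complex, the last sum is the Hilbert function of the Stanley–Reisner ring in degree $k$.

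Two questions are not settled here. The complexes in Theorem B need not be manifolds, so Lutz's conjecture remains open: the least number of vertices in a triangulation of $T^d$ lies between $2^{d/2+1}-1$ and $2^{d+1}-1$. We also do not know whether Theorem A holds for every closed aspherical manifold.

### Method

We attach a norm to a weighted complex, and show that a suitable cut divides the norm by almost $\sqrt k$. The cut minimizes an energy, and the gain comes from the second variation. After $d$ cuts the topology guarantees a common point, which forces the final norm to be at least 1.

This scheme is modelled on Schoen–Yau descent and Gromov's $\mu$-bubbles in scalar curvature geometry; see [G]. A different discrete descent appears in [ABHK]. The Gaussian computation was suggested by transport proofs of Young's inequality and the entropy power inequality [Ba, R]. Entropy on a simplex and a logarithmic barrier are also used, in a different argument, in [F+].

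## 2. The cutting lemma

Fix an integer $k\ge2$ and a finite simplicial complex $K$ with vertex set $V$. Distances are measured in the 1-skeleton. Points of $|K|$ are probability vectors on $V$ supported on faces.

Let $\mathcal M$ be the set of $\alpha\in\mathbb Z_{\ge0}^V$ with $\sum_u\alpha_u=k$ whose support is a face. We also view $\alpha$ as a multiset $\{u_1,\dots,u_k\}$. A *weight* is a function $c:\mathcal M\to(0,\infty)$. For $p\in[0,\infty)^V$ put
$$p^{\alpha/k}=\prod_u p_u^{\alpha_u/k},\qquad P_c(p)=\sum_{\alpha\in\mathcal M}c_\alpha\,p^{\alpha/k},\qquad \|c\|=\max_{\sum_u p_u=1}P_c(p),$$
with the convention $0^0=1$. The function $P_c$ is homogeneous of degree 1.

For $z\in\mathbb R^V$ define the *tilted weight*
$$c^z_\alpha=c_\alpha\exp\Big(-\frac1k\sum_{i<j}z_{u_i}z_{u_j}\Big).\tag{2}$$
Let $\varphi$ be the standard normal density, and put $s_\alpha(z)=\langle\alpha,z\rangle/\sqrt k$. Expanding the square gives
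$$c_\alpha^z=c_\alpha\,\frac{\varphi(s_\alpha(z))}{\prod_u\varphi(z_u)^{\alpha_u/k}}.\tag{3}$$

**Lemma 1.** *For every $\varepsilon\in(0,1)$ there is a positive integer $R=R(\varepsilon)$ with the following property. Let $A,B\subseteq V$ be at distance at least $R$, and let $c$ be a weight. Then there is $z\in\mathbb R^V$, positive on $A$ and negative on $B$, with*
$$\|c^z\|\le\frac{1+5\varepsilon}{\sqrt k}\,\|c\|.$$

*Proof.* Normalize so that $\|c\|=1$. Let $\zeta$ be a standard normal variable and put $G(t)=\mathbb E\,(t+\zeta)_+$. Then $G$ is positive and increasing, and
$$G''=\varphi,\qquad G(t)-G(-t)=t,\qquad t_+\le G(t)\le t_++1,\qquad G(0)>\tfrac13,\qquad \lim_{t\to-\infty}G(t)=0.$$
Put $\gamma=\varepsilon^2/20$. Choose $L>0$, then $\delta\in(0,\varepsilon]$, then $R$, so that
$$2G(-L)+\delta(L+2)+\frac{L+1}{R}\le\gamma.\tag{4}$$

**Step 1: the energy.** Define
$$I_\alpha(z)=\frac1k\sum_u\alpha_uG(z_u)-\frac1{\sqrt k}\,G(s_\alpha(z)),$$
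$$J_u(t)=\delta\big(G(t)+G(-t)\big)+\varepsilon\,\mathbf 1_A(u)\,G(-t)+\varepsilon\,\mathbf 1_B(u)\,G(t),$$
$$\mathcal E(p,z)=\sum_\alpha c_\alpha p^{\alpha/k}I_\alpha(z)+\sum_u p_uJ_u(z_u).$$
We have $I_\alpha\ge0$. Indeed, for independent standard normal variables $\zeta_i$, convexity gives
$$\frac1k\sum_i(z_{u_i}+\zeta_i)_+\ \ge\ \frac1{\sqrt k}\Big(s_\alpha(z)+\frac{\zeta_1+\dots+\zeta_k}{\sqrt k}\Big)_+,$$
and we take expectations. We also have $J_u(t)\ge\delta|t|$ and $J_u''\le3\varepsilon\varphi$.

For a positive probability vector $p$, it follows that $\mathcal V(p)=\min_z\mathcal E(p,z)$ is attained. We claim that
$$0\le\mathcal V(p)\le\gamma.\tag{5}$$
For $0\le j<R$, let $z^{(j)}$ equal $L$ on the vertices within distance $j$ of $A$, and $-L$ elsewhere. It equals $L$ on $A$ and $-L$ on $B$, so
$$J_u(z^{(j)}_u)\le\delta(L+2)+G(-L).$$
If $z^{(j)}$ is constant on the support of $\alpha$, then $I_\alpha(z^{(j)})\le G(-L)$. For each $\alpha$ it is nonconstant there for at most one $j$, and then $I_\alpha(z^{(j)})\le L+1$. Averaging over $j$ and using $P_c(p)\le1$ and (4) proves (5).

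By (5), every minimizer satisfies $\delta\sum_u p_u|z_u|\le\gamma$. So when $p$ varies in a compact set of positive probability vectors, the minimizers stay in a fixed compact set. In particular, $\mathcal V$ is continuous.

**Step 2: the choice of $p$.** Put
$$\mathcal F(p,z)=P_c(p)+\frac{20}{\varepsilon}\,\mathcal E(p,z)+\frac{\varepsilon}{|V|}\sum_u\log p_u .$$
The function $\min_z\mathcal F(p,z)$ is continuous on the open probability simplex and tends to $-\infty$ at its boundary. Fix a point $p$ where it is largest. Let $\mathcal Z$ be the compact set of minimizers of $\mathcal E(p,\cdot)$.

The convex hull of the gradients $\nabla_p\mathcal F(p,z)$, for $z\in\mathcal Z$, contains a constant vector. Otherwise, separation gives $h$ with $\sum_u h_u=0$ and
$$\min_{z\in\mathcal Z}\langle h,\nabla_p\mathcal F(p,z)\rangle>0.$$
By Danskin's theorem [D] on differentiating a minimum over a compact set, this number is the one-sided derivative of $\min_z\mathcal F(\cdot,z)$ at $p$ in direction $h$. That contradicts the choice of $p$.

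So there are a number $\kappa$ and a finitely supported probability distribution on $\mathcal Z$ such that
$$\partial_uP_c(p)+\frac{20}{\varepsilon}\,\mathbb E_z\,\frac{\partial\mathcal E}{\partial p_u}(p,z)+\frac{\varepsilon}{|V|\,p_u}=\kappa\qquad\text{for all }u\in V.\tag{6}$$
Multiply by $p_u$ and sum over $u$. Euler's identity and (5) give
$$\kappa=P_c(p)+\frac{20}{\varepsilon}\mathcal V(p)+\varepsilon\le1+2\varepsilon.$$
All three terms on the left of (6) are nonnegative, and $\partial\mathcal E/\partial p_u\ge J_u(z_u)$. Therefore
$$\partial_uP_c(p)\le1+2\varepsilon,\qquad \mathbb E_zJ_u(z_u)\le\frac{3\varepsilon}{20}\qquad\text{for all }u\in V.\tag{7}$$

**Step 3: a minimizer with the right signs.** If $u\in A$ and $z_u\le0$, then $J_u(z_u)\ge\varepsilon G(0)>\varepsilon/3$. By (7), this happens with probability at most $9/20$. Likewise, for each $u\in B$ the probability that $z_u\ge0$ is at most $9/20$.

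All mixed derivatives $\partial^2\mathcal E/\partial z_u\partial z_v$ with $u\ne v$ are nonpositive. Writing $\vee$ and $\wedge$ for the coordinatewise maximum and minimum, we get
$$\mathcal E(p,z\vee z')+\mathcal E(p,z\wedge z')\le\mathcal E(p,z)+\mathcal E(p,z').$$
Hence $\mathcal Z$ is closed under $\vee$ and $\wedge$. It therefore contains the coordinatewise median
$$z^*=\bigvee_{\Pr(\mathcal S)>1/2}\ \bigwedge_{z\in\mathcal S}z,$$
where $\mathcal S$ runs over subsets of the finite support of our distribution. Since $9/20<1/2$, the vector $z^*$ is positive on $A$ and negative on $B$. From now on, $z=z^*$.

**Step 4: the second variation.** The Hessian of $\mathcal E(p,\cdot)$ at $z$ is positive semidefinite. Note that
$$\sum_\alpha c_\alpha p^{\alpha/k}\,\frac{\alpha_u}{k}=p_u\,\partial_uP_c(p).$$
So, by (7), every $\xi\in\mathbb R^V$ satisfies
$$\begin{aligned}\sqrt k\sum_\alpha c_\alpha p^{\alpha/k}\varphi(s_\alpha(z))\Big(\frac{\langle\alpha,\xi\rangle}{k}\Big)^2&\le\sum_up_u\big(\partial_uP_c(p)\,\varphi(z_u)+J_u''(z_u)\big)\xi_u^2\\&\le(1+5\varepsilon)\sum_up_u\varphi(z_u)\xi_u^2.\end{aligned}\tag{8}$$
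Given a probability vector $q$, take $\xi_u=\sqrt{q_u/(p_u\varphi(z_u))}$. The last line of (8) then equals $1+5\varepsilon$. By the AM–GM inequality,
$$\Big(\frac{\langle\alpha,\xi\rangle}{k}\Big)^2\ge\prod_u\xi_u^{2\alpha_u/k}=\frac{q^{\alpha/k}}{p^{\alpha/k}\prod_u\varphi(z_u)^{\alpha_u/k}}.$$
By (3), the left side of (8) is therefore at least $\sqrt k\,P_{c^z}(q)$. Since $q$ was arbitrary, the lemma follows. ∎

## 3. The lower bounds

Call pairs $(A_1,B_1),\dots,(A_d,B_d)$ of subsets of $V$ *essential* if the following holds. Whenever each $z^i\in\mathbb R^V$ is positive on $A_i$ and negative on $B_i$, some $\mu\in|K|$ satisfies $\langle\mu,z^i\rangle=0$ for all $i$.

**Proposition 2.** *Suppose that $K$ has $d$ essential pairs, each with $\operatorname{dist}(A_i,B_i)\ge R(\varepsilon)$. Then*
$$\max_{u\in V}\sum_{\alpha\in\mathcal M}\frac{\alpha_u}{k}\ \ge\ \Big(\frac{\sqrt k}{1+5\varepsilon}\Big)^d.$$

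*Proof.* Start with the weight $c\equiv1$. The AM–GM inequality gives $p^{\alpha/k}\le\sum_u\alpha_up_u/k$, so $\|c\|$ is at most the left side.

Apply Lemma 1 to the $d$ pairs in turn, each time to the current tilted weight. This produces $z^1,\dots,z^d$ and a final weight $c'$ with
$$\|c'\|\le\Big(\frac{1+5\varepsilon}{\sqrt k}\Big)^d\|c\|.$$
It remains to show that $\|c'\|\ge1$.

Choose $\mu\in|K|$ with $\langle\mu,z^i\rangle=0$ for all $i$. Sample $u_1,\dots,u_k$ independently from $\mu$. Let $\alpha\in\mathcal M$ be the resulting multiset and $\nu$ its law. By (2) and independence, $\mathbb E\log c'_\alpha=0$. Writing $H$ for Shannon entropy, Jensen's inequality gives
$$\log P_{c'}(\mu)\ \ge\ \log\mathbb E\,\frac{c'_\alpha\,\mu^{\alpha/k}}{\nu(\alpha)}\ \ge\ \mathbb E\log\frac{c'_\alpha\,\mu^{\alpha/k}}{\nu(\alpha)}\ =\ H(\alpha)-H(u_1).$$
Finally, $H(\alpha)\ge H(\alpha\mid u_2,\dots,u_k)=H(u_1)$. ∎

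**Proof of Theorem D.** Fix $\varepsilon\in(0,1)$ and let $R=R(\varepsilon)$. Choose $\eta$ so small that every subset of $S^d$ of diameter at most $\eta$ that meets $[-1,1]^d$ lies in $\mathbb R^d$ and has $\ell_\infty$-diameter at most $1/(4R)$. Take $F:\widetilde X\to S^d$ as in the definition of $d$-enlargeability.

The set $Y=F^{-1}([-1,1]^d)$ is compact. Let $X'$ be the finite union of the closed cells that meet $Y$. Let $K$ be the simplicial complex whose faces are the vertex sets of the cells of $X'$. Barycentric coordinates define a continuous map $\beta:X'\to|K|$. Put
$$A_i=\{u\in V:F_i(u)\ge\tfrac12\},\qquad B_i=\{u\in V:F_i(u)\le-\tfrac12\}.$$
These sets are at distance at least $R$ in $K$.

We check that the pairs are essential. Given $z^1,\dots,z^d$ with the prescribed signs, define $Z:Y\to\mathbb R^d$ by $Z_i(x)=\langle\beta(x),z^i\rangle$. If $|F_i(x)|\ge3/4$, then the vertices of a cell containing $x$ all lie in $A_i$ or all lie in $B_i$. So $Z_i(x)$ has the same sign as $F_i(x)$.

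Suppose that $Z$ has no zero. On $Y$ put $\chi=\min(1,\,4-4\|F\|_\infty)$. Consider the homotopy $F+t\chi(Z-F)$, $0\le t\le1$, extended by $F$ outside $Y$. Its final map omits $0$. Where $\chi=1$ it equals $Z$, and elsewhere in $Y$ the sign agreement applies. Since $S^d\setminus\{0\}$ strongly deformation retracts to $\infty$, this contradicts the choice of $F$. So the pairs are essential, and Proposition 2 applies to $K$.

Call a point of a cell a *grid point* if its barycentric coordinates lie in $\frac1k\mathbb Z$. For each $\alpha\in\mathcal M$, the point $\alpha/k$ is the image under $\beta$ of a grid point. An open $j$-cell has $\binom{k-1}{j}$ grid points, and each barycentric coordinate has average $1/(j+1)$ over them. Covering maps preserve the numbers $f_j(u)$. So if $\bar u$ is the image of $u$ in $X$, then
$$\sum_{\alpha\in\mathcal M}\frac{\alpha_u}{k}\le\sum_j\frac{f_j(\bar u)}{j+1}\binom{k-1}{j}.$$
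Since $X$ has finitely many vertices, letting $\varepsilon\to0$ proves (1). The last assertion follows from $\sum_uf_j(u)=(j+1)f_j(X)$. ∎

**Lemma 3.** *A generalized complex $X$ is $d$-enlargeable in each of the following cases.*

1. *$X$ is homeomorphic to an enlargeable $d$-manifold $M$.*
2. *Some map $g$ from $X$ to an enlargeable $d$-manifold $M$ is nonzero on $H_d(\,\cdot\,;\mathbb Q)$.*
3. *Some $d$ classes in $H^1(X;\mathbb Q)$ have nonzero product.*

*Proof.* In case 1, let $g$ be the homeomorphism. In cases 1 and 2, take an $\eta$-Lipschitz map $f:\widetilde M\to S^d$ as in the definition of an enlargeable manifold. Let $\widetilde X$ be the pullback cover and $\tilde g:\widetilde X\to\widetilde M$ the induced proper map. Put $F=f\circ\tilde g$.

The images of cells under $\tilde g$ have diameter bounded independently of the cover, as one sees by lifting them to the universal cover of $M$. So their images under $F$ have diameter $O(\eta)$.

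In case 1, $F$ has nonzero degree. In case 2, choose a cycle with image $a[M]$, where $a\ne0$, and lift it to a locally finite cycle of $\widetilde X$. The pullback under $F$ of the generator of $H^d(S^d,\infty)$ is a compactly supported class. It takes the value $\pm a\deg f\neq0$ on the lifted cycle. In both cases $F$ has no compactly supported null-homotopy.

In case 3, scale the classes to be integral. They define a map $X\to T^d$ as in case 2. ∎

**Proof of Theorem A and of the lower bound in Theorem B.** Use Lemma 3 and take $k=2$ in (1). This gives $1+\frac12\deg u\ge2^{d/2}$. ∎

**Proof of the lower bounds in Theorem C.** The simplices of a singular cycle, together with their iterated faces, form a $\Delta$-complex that maps to $M$. So in both situations Lemma 3 gives a $d$-enlargeable complex $X$ in which every cell is a face of a $d$-cell.

The sum $\sum_jf_j(X)\binom{k-1}{j}$ counts the grid points of $X$, and a closed $d$-simplex has $\binom{k+d}{d}$ grid points. Taking $k=d$ in Theorem D gives
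$$d^{d/2}\le\binom{2d}{d}f_d(X)\le4^df_d(X).\qquad∎$$

## 4. A small complex homotopy equivalent to the torus

We now prove the upper bound in Theorem B. We take the nerve of a random periodic cover of $\mathbb R^d$ by convex sets, and delete edges so that the quotient becomes simplicial. The convex set is chosen so that the deletion preserves the homotopy type.

We use the **Minkowski–Hlawka theorem** [H] in the following form. Let $f$ be a bounded, compactly supported, Riemann integrable function on $\mathbb R^d$, and let $v,\eta>0$. Then some lattice $\Lambda$ of determinant $v$ satisfies
$$\sum_{\lambda\in\Lambda\setminus\{0\}}f(\lambda)\le\frac1v\int f+\eta.$$

The open Voronoi cell of a lattice $\Lambda$ is
$$S=\{w:\langle w,\lambda\rangle<|\lambda|^2/2\ \text{ for all }\lambda\in\Lambda\setminus\{0\}\}.$$
It is symmetric and contains $0$. No two of its points are congruent modulo $\Lambda$.

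Assume that $d$ is large, and put
$$m=d^2,\qquad q=\frac1{80m},\qquad \tau=\sqrt{2d\log(1/q)},\qquad\theta=\frac1{20d}.$$

**Lemma 4.** *There are a lattice $\Lambda$ and a bounded open convex set $D=-D$ such that:*

1. *$\det\Lambda/\operatorname{vol}D\le2^{d/2}e^{O(\sqrt{d\log d})}$;*
2. *for every $a\in D$, we have $\operatorname{vol}\{y\in D:y-a\notin S\}\le4q\operatorname{vol}D$;*
3. *$D$ maps injectively to $\mathbb R^d/\Lambda$.*

*Proof.* We use an exponential moment bound of the kind familiar from lattice coding [P]. Its role here is to make $D$ convex.

Let $\mathbb B$ be the open ball of radius $\sqrt d$ about $0$, and let $y$ be uniform in $\mathbb B$. For $a\in\mathbb B$ and $\lambda\in\mathbb R^d$ put
$$h(a,\lambda)=\mathbb E_y\exp\Big[\tfrac12\Big(\langle y-a,\lambda\rangle-\tfrac12|\lambda|^2+\langle y,a\rangle+\tau\Big)\Big].$$
A Gaussian integral gives
$$\int_{\mathbb R^d}h(a,\lambda)\,d\lambda=(4\pi)^{d/2}e^{\tau/2}\,\mathbb E_y\,e^{(|y|^2+|a|^2)/4}\le(4\pi e)^{d/2}e^{\tau/2}.$$
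Average $h(a,\lambda)$ over $a\in\mathbb B$, restrict to $|\lambda|\le4\sqrt d$, and apply the Minkowski–Hlawka theorem. We get a lattice with
$$\det\Lambda=\frac4q\,(4\pi e)^{d/2}e^{\tau/2}$$
for which the function
$$\Psi(a)=\sum_{\lambda\in\Lambda,\ 0<|\lambda|\le4\sqrt d}h(a,\lambda)$$
has mean at most $q/2$ on $\mathbb B$.

The function $\Psi$ is continuous and even. It is convex because each exponent is affine in $a$. Hence
$$D=\{a\in\mathbb B:\Psi(a)<q\}$$
is open, convex and symmetric. Markov's inequality gives $\operatorname{vol}D\ge\frac12\operatorname{vol}\mathbb B$. By Stirling's formula, $\operatorname{vol}\mathbb B=(2\pi e)^{d/2}/\Theta(\sqrt d)$. This proves part 1.

Fix $a\in D$. If $y-a\notin S$, then $\langle y-a,\lambda\rangle\ge|\lambda|^2/2$ for some nonzero $\lambda\in\Lambda$, and this forces $|\lambda|\le4\sqrt d$. If also $\langle y,a\rangle\ge-\tau$, then the exponential in $h(a,\lambda)$ is at least 1. Therefore
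$$\Pr(y-a\notin S)\le\Psi(a)+\Pr(\langle y,a\rangle<-\tau).$$
The cap $\{y\in\mathbb B:\langle y,a\rangle<-\tau\}$ lies in a ball of radius $\sqrt{d-\tau^2/d}$. Its probability is thus at most $(1-\tau^2/d^2)^{d/2}\le q$. So the set in part 2 has volume at most $2q\operatorname{vol}\mathbb B\le4q\operatorname{vol}D$.

Finally, let $a,a'\in D$ be congruent modulo $\Lambda$. Since $8q<1$, part 2 gives a point $y$ with $y-a\in S$ and $y-a'\in S$. Hence $a=a'$, which proves part 3. ∎

Choose a maximal family of disjoint translates of $\frac\theta2D$ in $\mathbb R^d/\Lambda$. Let $N\subset\mathbb R^d$ be the periodic set of their centres. Then
$$N+\theta D=\mathbb R^d,\qquad |N/\Lambda|\le\Big(\frac2\theta\Big)^d\frac{\det\Lambda}{\operatorname{vol}D}=e^{O(d\log d)}.$$
Call two points *compatible* if their difference lies in $S$.

**Lemma 5.** *There is a $\Lambda$-periodic set $W$ with $|W/\Lambda|\le2m\det\Lambda/\operatorname{vol}D$ and the following property. For each $x_0\in N$, some point $u(x_0)\in W\cap(x_0+(1-2\theta)D)$ is compatible with every point of $W\cap(x_0+D)$.*

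*Proof.* Let $W$ be the lift of a Poisson process of intensity $m/\operatorname{vol}D$ on $\mathbb R^d/\Lambda$. The size bound holds with probability at least $1/2$, by Markov's inequality.

Fix $x_0\in N$. By Lemma 4(3), the number $n$ of points of $W$ in $x_0+D$ is Poisson with mean $m$. So $m/2\le n\le2m$, except with probability $e^{-\Omega(m)}$. Condition on such an $n$, and write the points as $x_0+y_1,\dots,x_0+y_n$, with the $y_i$ independent and uniform in $D$.

An index $i$ can be unsuitable in three ways:

- $y_i\notin(1-2\theta)D$. This has probability at most $2\theta d=1/10$.
- $y_i$ is incompatible with an earlier point. Given the earlier points, this has probability at most $4qn\le1/10$, by Lemma 4(2).
- $y_i$ is incompatible with a later point. The same bound holds when the points are exposed in reverse order.

Each of the three counts is stochastically dominated by a binomial variable with parameters $n$ and $1/10$. By Hoeffding's inequality, all three are less than $n/3$, except with probability $e^{-\Omega(m)}$. In that case a suitable index exists.

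Since $m=d^2$ and $|N/\Lambda|=e^{O(d\log d)}$, a union bound completes the proof. ∎

**Proof of the upper bound in Theorem B.** For a finite set $\sigma\subset W$, put
$$U_\sigma=\bigcap_{v\in\sigma}\big(v+(1-\theta)D\big).$$
Let $\widetilde K$ consist of the pairwise compatible sets $\sigma$ with $U_\sigma\ne\emptyset$. This is a locally finite, $\Lambda$-invariant simplicial complex.

A vertex $v$ and all its neighbours lie in $v+S$, so they are pairwise incongruent modulo $\Lambda$. Thus distinct vertices in one orbit have distance at least 3. It follows that $\Lambda$ acts freely and that $\widetilde K/\Lambda$ is a simplicial complex with vertex set $W/\Lambda$. By Lemmas 4 and 5, it has at most $2^{d/2}e^{O(\sqrt{d\log d})}$ vertices.

It remains to show that $\widetilde K$ is contractible. Then $\widetilde K/\Lambda$ is a $K(\mathbb Z^d,1)$, and hence homotopy equivalent to $T^d$.

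For $x\in\mathbb R^d$, let $W_x=\{v\in W:x\in v+(1-\theta)D\}$. If $x_0\in N$ and $x\in x_0+\theta D$, then
$$u(x_0)\in W_x\subseteq x_0+D.$$
So $u(x_0)$ is compatible with every point of $W_x$. Consequently, if $\sigma$ is a face (possibly empty) and $x\in U_\sigma$, then
$$\sigma\cup\{u(x_0):x_0\in N,\ x\in x_0+\theta D\}\quad\text{is a face of }\widetilde K.\tag{9}$$

Take a partition of unity $(\chi_{x_0})$ subordinate to the cover $(x_0+\theta D)_{x_0\in N}$. By (9), the barycentric combination
$$s(x)=\sum_{x_0\in N}\chi_{x_0}(x)\,u(x_0)$$
defines a continuous map $s:\mathbb R^d\to|\widetilde K|$ that sends each $U_\sigma$ into the closed star of $\sigma$.

Define $b:|\widetilde K|\to\mathbb R^d$ by sending the barycentre of each nonempty face $\sigma$ to a point of $U_\sigma$, and extending affinely over the barycentric subdivision. By convexity, $b$ sends the simplex of a chain $\sigma_0\subset\dots\subset\sigma_r$ into $U_{\sigma_0}$.

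So both $s\circ b$ and the identity send this simplex into the closed star of $\sigma_0$. These stars are contractible, and they can only shrink when we pass to a subchain. By the carrier lemma [Bj, Lemma 10.1], $s\circ b$ is homotopic to the identity. Since $s\circ b$ factors through $\mathbb R^d$, the complex $\widetilde K$ is contractible. ∎

## 5. A triangulation with few facets

We prove the upper bound in Theorem C, using the classical computation for Poisson–Delaunay triangulations; see [SW]. Let $\omega\le(2\pi e/d)^{d/2}$ be the volume of the unit ball.

By the Minkowski–Hlawka theorem, there is a lattice $\Lambda$ of determinant $2\cdot5^d\omega$ with no nonzero vector of length at most 5. Take a Poisson process on $\mathbb R^d/\Lambda$ whose intensity $\rho$ satisfies $\rho\omega=10d\,2^d$, and lift it to $\mathbb R^d$.

A maximal $\frac12$-separated subset of the torus has at most $2\cdot20^d$ points. A ball of radius $\frac12$ contains no Poisson point with probability $e^{-10d}$. So with probability greater than $3/4$, every point of the torus is within distance 1 of a Poisson point.

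On this event all Delaunay cells have circumradius at most 1. The vertices of such a cell come from distinct points of the process, so almost surely every cell is a simplex. Edges have length at most 2, so distinct vertices in one $\Lambda$-orbit have graph distance at least 3. The quotient is therefore a simplicial triangulation of $T^d$.

Let $Q$ be the number of orbits of $(d+1)$-point sets with an empty circumball of radius at most 1. On the event above, $Q$ is the number of facets.

Parametrize $d+1$ points as $x_i=x+re_i$, with $e_0,\dots,e_d$ unit vectors. By the Blaschke–Petkantschin formula [SW, Theorem 7.3.1], the Jacobian is $r^{d^2-1}|\det E|$, where $E$ has columns $(1,e_i)$. For independent uniform unit vectors $e_i$, expanding the determinant gives
$$\mathbb E(\det E)^2=(d+1)!\,d^{-d}\le d+1.$$
Mecke's formula for Poisson processes now yields
$$\begin{aligned}\mathbb EQ&\le\det\Lambda\cdot\frac{\rho^{d+1}(d\omega)^{d+1}}{(d+1)!}\,\sqrt{d+1}\int_0^\infty r^{d^2-1}e^{-\rho\omega r^d}\,dr\\&=\det\Lambda\cdot\rho\omega\cdot\frac{d^{d-1}}{\sqrt{d+1}}\ \le\ 20\,(200\pi e\,d)^{d/2}.\end{aligned}$$
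With probability at least $1/2$ we have $Q\le2\,\mathbb EQ$. So both events hold for some outcome, and Theorem C follows. ∎

## References

[ABHK] S. Avvakumov, A. Balitskiy, A. Hubard, R. Karasev, *Systolic inequalities for the number of vertices*, arXiv:2106.10429.

[AK] S. Avvakumov, R. Karasev, *Tensor rank of the determinant and periodic triangulations of $\mathbb R^n$*, arXiv:2509.22333.

[AM] P. Arnoux, A. Marin, *The Kühnel triangulation of the complex projective plane from the view point of complex crystallography, II*, Mem. Fac. Sci. Kyushu Univ. Ser. A 45 (1991).

[Ba] F. Barthe, *Optimal Young's inequality and its converse: a simple proof*, Geom. Funct. Anal. 8 (1998).

[Bj] A. Björner, *Topological methods*, in Handbook of Combinatorics, Elsevier, 1995.

[D] J. M. Danskin, *The theory of max-min, with applications*, SIAM J. Appl. Math. 14 (1966).

[F+] F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti, A. Vasileuski, *A topological Figiel–Lindenstrauss–Milman theorem and its applications*, arXiv:2609.10402.

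[G] M. Gromov, *Four lectures on scalar curvature*, arXiv:1908.10612.

[GL] M. Gromov, H. B. Lawson, *Positive scalar curvature and the Dirac operator on complete Riemannian manifolds*, Publ. Math. IHÉS 58 (1983).

[H] E. Hlawka, *Zur Geometrie der Zahlen*, Math. Z. 49 (1943).

[K] S. Klee, *The fundamental group of balanced simplicial complexes and posets*, Electron. J. Combin. 16(2) (2009).

[KL] W. Kühnel, G. Lassmann, *Combinatorial $d$-tori with a large symmetry group*, Discrete Comput. Geom. 3 (1988).

[KW] M. Karoubi, C. Weibel, *On the covering type of a space*, Enseign. Math. 62 (2016).

[L] F. H. Lutz, *Triangulated manifolds with few vertices: combinatorial manifolds*, arXiv:math/0506372.

[LLN] S. Lee, G. Lim, E. Nevo, *The minimum size of the 3-dimensional torus*, arXiv:2611.15358.

[MN] S. Murai, I. Novik, *Face numbers and the fundamental group*, arXiv:1606.02550.

[P] G. Poltyrev, *On coding without restrictions for the AWGN channel*, IEEE Trans. Inform. Theory 40 (1994).

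[R] O. Rioul, *Yet another proof of the entropy power inequality*, IEEE Trans. Inform. Theory 63 (2017).

[SW] R. Schneider, W. Weil, *Stochastic and Integral Geometry*, Springer, 2008.
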